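\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Zp}{\Z^\wedge_p}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\holim}{\operatorname{holim}}
\newcommand{\colim}{\operatorname{colim}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\title[Periodic families and $p$-completed classifying spaces]
{Periodic families in the homotopy groups of $p$-completed classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a connected space whose mod $p$ cohomology is a finitely generated
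algebra. We show that either the universal cover of $X^\wedge_p$ is a finite
product of copies of $K(\Zp,2)$, or $X^\wedge_p$ has non-trivial
$v_n$-periodic homotopy groups for infinitely many $n$. In the second case its
non-trivial homotopy groups occur with bounded gaps. The space $X$ need not be
nilpotent or $\F_p$-good. We apply this to classifying spaces, and to the
Whitehead theorem for periodic homotopy groups.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Serre~\cite{Se53}, a non-contractible simply connected finite
complex has non-trivial homotopy groups in infinitely many degrees. McGibbon and
Neisendorfer~\cite{MN} found $p$-torsion in infinitely many of them when the
mod $p$ cohomology is non-trivial. Lannes and Schwartz~\cite{LS}, and then Dwyer
and Wilkerson~\cite{DW}, weakened finiteness to local finiteness over the
Steenrod algebra, first of the cohomology and then of its indecomposables.
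Castellana, Crespo, and Scherer~\cite[Theorem~2.3]{CCS} extended this to
$p$-complete spaces with a fundamental group. They deduced
in~\cite[Theorem~4.1]{CCS} that a $p$-completed classifying space is aspherical
or has $p$-torsion in infinitely many homotopy groups, for four families of
groups. This includes earlier results of Levi~\cite{Levi} and of Bastardas and
Descheemaker~\cite{BD}; see also Klaus~\cite{Kl}.

These theorems do not say how often the non-trivial groups occur. Moreover, the
groups of virtually finite mod $p$ cohomology are treated in~\cite{CCS} only
under a condition which makes them $\F_p$-good, and many of them are
bad~\cite{Bo92,BF}. Our main result deals with both points.

\medskip
\noindent\textbf{Theorem~\ref{thm main}.}
{\it Let $X$ be a connected space such that $H^*(X;\F_p)$ is a finitely
generated algebra. Then exactly one of the following holds:
\begin{itemize}
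\item[(1)] the universal cover of $X^\wedge_p$ is $K(\Zp,2)^r$ for some integer
$r\geq 0$,
\item[(2)] $X^\wedge_p$ has non-trivial $v_n$-periodic homotopy groups for
infinitely many $n$.
\end{itemize}
In the second case there is an $L$ such that any $L$ consecutive homotopy groups
of $X^\wedge_p$ include a non-trivial one. Infinitely many of them contain
$p$-torsion, and every iterated loop space of $X^\wedge_p$ has infinitely many
non-trivial $k$-invariants.}
\medskip

Finite generation cannot be replaced by the local finiteness hypothesis
of~\cite{LS,DW,CCS}. Example~\ref{ex gaps} is a $2$-connected space with locally
finite cohomology, arbitrarily long gaps in its homotopy groups, and no periodic
homotopy at all.

The closest earlier result is the Whitehead theorem of Barthel, Heuts, and
Meier~\cite{BHM}: a simple map of nilpotent finite complexes which is a
$v_n$-periodic equivalence for every $n\geq 0$ is a $p$-local equivalence. It
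provides one non-trivial height $n\geq1$ for a simply connected finite complex
which is rationally, but not $p$-locally, contractible. For rationally
hyperbolic finite complexes, bounded gaps are known from rational homotopy
theory~\cite{Ha}. To our knowledge the existence of infinitely many heights is
new even for simply connected finite complexes. We prove it in a relative form,
which shows that any finite set of positive heights can be omitted from the
Whitehead theorem.

\medskip
\noindent\textbf{Corollary~\ref{cor Whitehead}.}
{\it Let $f$ be a map of simply connected finite complexes which is a
$v_n$-periodic equivalence for all sufficiently large $n$. If $\pi_2f\otimes\Q$
is surjective, then $f$ is a $p$-local equivalence.}
\medskip

For classifying spaces the factors $K(\Zp,2)$ do not appear, and for finite
groups the gaps have an eventual bound which depends only on $p$.

\medskip
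\noindent\textbf{Theorem~\ref{thm groups}.}
{\it Let $X$ be the classifying space of
\begin{itemize}
\item[(1)] a finite group,
\item[(2)] a $p$-local finite group,
\item[(3)] a finitely generated virtually nilpotent group, or
\item[(4)] a group with mod $p$ cohomology of finite type which has a normal
subgroup $N$ of finite index such that $H^j(N;\F_p)=0$ for large $j$.
\end{itemize}
Then either $X^\wedge_p$ is aspherical, or it has non-trivial $v_n$-periodic
homotopy groups for infinitely many $n$. In the latter case, for the families
{\rm(1)} and {\rm(2)}, one of these heights is $n=1$, and any $2p-1$ consecutive
homotopy groups ($9$ if $p=2$) of sufficiently large degree include one with
$p$-torsion.}
\medskip

As in~\cite{BHM}, we use Bousfield's theorem that a torsion space without
periodic homotopy has the Morava $K$-theory of a Postnikov section. We apply it
to spaces of maps from a finite complex to $X^\wedge_p$, which are far from
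finite. The new ingredient is Proposition~\ref{prop lift}: each continuous
mod~$p$ cohomology class of such a mapping space lifts to connective Morava
$K$-theory at all large heights.

\section{Null loop spaces}
\label{sec null}

We fix a prime $p$ and write $H^*$ for mod $p$ cohomology, $X^\wedge_p$ for the
Bousfield--Kan completion, and $X[m]$ for the $m$-th Postnikov section. Spaces
are pointed. A space $Z$ is \emph{$B\Z/p$-null} if the evaluation
$\map(B\Z/p,Z)\to Z$ is a weak equivalence. This property passes to components,
covering spaces, the spaces $\map_*(A,Z)$, and homotopy fibers of maps between
null spaces.

A space is \emph{$p$-finite} if it has finitely many components, each with
finitely many non-trivial homotopy groups, all of them finite $p$-groups. We
avoid goodness by working with towers of such spaces. We use the following
standard facts, for which see \cite[I.4, III.6]{BK}, \cite[\S3]{La}, and
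\cite{Mo}. Here $X$ is connected and $H^*X$ is of finite type.

\begin{itemize}
\item[(C1)] There is a natural tower $\{X_i\}$ of connected $p$-finite spaces
under $X$ with $X^\wedge_p\simeq\holim X_i$ and $\colim H^*X_i\cong H^*X$. It
consists of Postnikov sections of the Bousfield--Kan tower.
\item[(C2)] A map of towers of connected $p$-finite spaces which induces an
isomorphism on $\colim H^*$ induces a weak equivalence on homotopy limits.
\item[(C3)] Lannes' functor $T$ commutes with colimits, and
$TH^*Z\cong H^*\map(B\Z/p,Z)$ if $Z$ is $p$-finite. Homotopy classes of maps
$B\Z/p\to X^\wedge_p$ correspond bijectively to maps of unstable algebras
$H^*X\to H^*B\Z/p$.
\end{itemize}

For any tower $\{Z_i\}$ of $p$-finite spaces and $j\geq1$, the group
$\pi_j\holim Z_i=\lim\pi_jZ_i$ is a pro-$p$ group. Recall that an abelian
pro-$p$ group $\pi$ with $\pi/p\pi=0$ is trivial.

The first lemma is one implication of \cite[Lemma~1.1]{CCS}, without the
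completeness assumption.

\begin{Lem}
\label{lem null}
Let $X$ be a connected space such that $H^*X$ is of finite type and the module
of indecomposables $QH^*X$ is locally finite. Then $\Omega(X^\wedge_p)$ is
$B\Z/p$-null.
\end{Lem}

\begin{proof}
The hypothesis implies that $H^*X$ maps isomorphically to the component of
$TH^*X$ at the trivial homomorphism, see \cite[3.2]{DW} or
\cite[3.9.7, 6.4.5]{Sc}. Let $M_i$ be the component of the constant map in
$\map(B\Z/p,X_i)$. By (C1) and (C3) the evaluations $M_i\to X_i$ induce an
isomorphism on $\colim H^*$, so $\holim M_i\simeq X^\wedge_p$ by (C2). Now loop
this equivalence and use $\Omega M_i=\map(B\Z/p,\Omega X_i)$.
\end{proof}

The next proof is that of McGibbon and Neisendorfer~\cite{MN}. We include it
because our homotopy groups need not be finitely generated over $\Zp$.

\begin{Prop}
\label{prop MN}
Let $Z$ be a space such that $\Omega Z$ is $B\Z/p$-null and $\pi_jZ$ is a
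pro-$p$ group for $j\geq2$. If $\pi_jZ$ has no $p$-torsion for all large $j$,
then $\pi_2Z$ is torsion free and $\pi_jZ=0$ for $j\geq3$.
\end{Prop}

\begin{proof}
Let $k\geq2$ be minimal such that $\pi_jZ$ is torsion free for all $j\geq k$.
For $a\geq\max(k,3)$, let $W$ be the universal cover of the base point component
of $\Omega^{a-2}Z$. It is a $B\Z/p$-null loop space with torsion free homotopy
groups. An element $\alpha\in\pi_aZ=\pi_2W$ gives a map $\C P^\infty\to W[2]$.
The successive obstructions to lifting it to $W$ vanish rationally, as do the
$k$-invariants of a loop space. They lie in the groups
$H^{j+1}(\C P^\infty;\pi_jW)$, which embed in
$H^{j+1}(\C P^\infty;\pi_jW\otimes\Q)$. So a lift exists. Its restriction to
$B\Z/p$ is null-homotopic, hence $\alpha$ vanishes in
$H^2(B\Z/p;\pi_aZ)=\pi_aZ/p$. Therefore $\pi_aZ=0$.

If $k\geq3$, it follows that the base point component of $\Omega^{k-2}Z$ is a
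$B\Z/p$-null $K(\pi_{k-1}Z,1)$. Then $\pi_{k-1}Z$ is torsion free, against the
choice of $k$. Thus $k=2$.
\end{proof}

\section{Lifting classes to Morava $K$-theory}
\label{sec lift}

We call a space \emph{Noetherian} if it is connected and its mod $p$ cohomology
is a finitely generated algebra. Finite generation enters through the following
linear bound, a graded-commutative version of the finiteness of Backelin's
rate~\cite{Ba}.

\begin{Lem}
\label{lem rate}
Let $H$ be a connected, finitely generated, graded-commutative $\F_p$-algebra.
There is a $\lambda\geq1$ such that, for every $s$, the group
$\Tor^H_s(\F_p,\F_p)$ lies in internal degrees at most $\lambda s$.
\end{Lem}

\begin{proof}
Choose $x_1,\dots,x_k$ of positive even degree such that $H$ is a finitely
generated $\F_p[x_1,\dots,x_k]$-module. The Koszul complex
$K=H\otimes\Lambda(e_1,\dots,e_k)$, with $de_i=x_i$, is a differential graded
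algebra with finite dimensional homology. Let $D\geq1$ bound the internal
degrees of this homology.

We resolve $\F_p$ by attaching free $K$-cells. Start with $P^{(0)}=K$. Obtain
$P^{(s+1)}$ from $P^{(s)}$ by attaching cells of homological degree $s+1$ along
a homogeneous basis of the kernel of $H_s(P^{(s)})\to H_s(\F_p)$. Suppose that
the cells of degree $j\leq s$ have internal degree at most $Dj$. The filtration
by cells shows that the homology of $P^{(s)}$ lies in internal degrees at most
$D+Ds$, so the same bound holds for $j=s+1$. The union of the $P^{(s)}$ is a
free $H$-resolution of $\F_p$. It has a basis consisting of the products of a
monomial in the $e_i$ with a cell. Take $\lambda=\max(D,|x_1|,\dots,|x_k|)$.
\end{proof}

For the rest of this section $f\colon X\to Y$ is a map of Noetherian spaces, and
$\lambda$ is a constant as above for both $H^*X$ and $H^*Y$. Let $F$ and $F_i$
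be the homotopy fibers of $f^\wedge_p$ and of $f_i\colon X_i\to Y_i$. Fix a
finite pointed simplicial set $U$ and put
$$
V=S^1\wedge U,\qquad W=\map_*(V,F),\qquad W_i=\map_*(V,F_i).
$$
The spaces $W_i$ are $p$-finite and $W\simeq\holim W_i$. A class in $H^*W$ is
\emph{continuous} if it comes from some $H^*W_i$.

We use the usual cosimplicial model of a mapping space. Let
$C=V\wedge\Delta^1$ be the reduced cone on $V$. For a pointed map
$g\colon A\to B$, define a cosimplicial space by
$$
Z^n(g)=\map_*(V_n,A)\times_{\map_*(V_n,B)}\map_*(C_n,B).
$$
This is a homotopy pull-back, and it is a finite product of copies of $A$ and
$B$. The homotopy limit of $Z^\bullet(g)$ is the homotopy fiber of
$\map_*(V,g)$. Consider the partial totalizations of suspension spectra
$$
S_r(g)=\holim_{\Delta_{\leq r}}\Sigma^\infty_+Z^\bullet(g).
$$
There are maps $\Sigma^\infty_+W\to\Sigma^\infty_+W_i\to S_r(f_i)$, compatible
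as $i$ and $r$ vary. Since $S_r$ is a finite homotopy limit of spectra, (C1) and
the K\"unneth formula give
$$
M_r^*:=H^*S_r(f)\cong\colim_iH^*S_r(f_i).
$$

\begin{Lem}
\label{lem filtration}
\begin{itemize}
\item[(1)] The map $\colim_rM^*_r\to\colim_iH^*W_i$ is an isomorphism.
\item[(2)] The map $M^n_r\to M^n_{r+1}$ is zero if $n>\lambda r$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) The mod $p$ cochain functor $C^*$ takes homotopy pull-backs of $p$-finite
spaces to homotopy push-outs of $E_\infty$-algebras. This is Dwyer's convergence
theorem for the Eilenberg--Moore spectral sequence~\cite{Dw}, applied over each
component of the base; a finite $p$-group acts nilpotently on any
$\F_p$-vector space. See \cite{Ma,Lu} for this formulation.

Hence, for a $p$-finite space $Z$, the functor $A\mapsto C^*\map_*(A,Z)$ from
finite pointed complexes to augmented $E_\infty$-algebras preserves finite
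homotopy colimits. It therefore agrees with the tensor $A\mapsto A\otimes C^*Z$,
which preserves all homotopy colimits. In particular
$|C^*\map_*(A_\bullet,Z)|\simeq C^*\map_*(A,Z)$ for a finite simplicial set $A$.
Push-outs commute with realization, so $|C^*Z^\bullet(f_i)|\simeq C^*W_i$. The
realization is computed on underlying complexes, and its $r$-skeleton is
$C^*S_r(f_i)$. Thus $\colim_rH^*S_r(f_i)\cong H^*W_i$. Now take the colimit
over~$i$.

(2) We first show that
\begin{equation}
\label{eq line}
\pi_sH^tZ^\bullet(f)=0\quad\text{for } t>\lambda s.
\end{equation}
Separating the simplicial coordinate of $S^1$ from that of
$U\subset U\wedge\Delta^1$, we write $Z^\bullet(f)$ as the diagonal of a
bicosimplicial space. Its $q$-th row is $\map_*(S^1_\bullet,X^a\times Y^b)$,
with $a$ and $b$ depending on $q$. The cohomology of this row is the bar
construction on $(H^*X)^{\otimes a}\otimes(H^*Y)^{\otimes b}$. Its homotopy is a
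tensor product of copies of $\Tor^{H^*X}(\F_p,\F_p)$ and
$\Tor^{H^*Y}(\F_p,\F_p)$, so $\pi_j$ of each row lies in internal degrees at
most $\lambda j$. By the spectral sequence of a bisimplicial vector space,
$\pi_s$ of the diagonal is filtered by subquotients of such groups with
$j\leq s$. This proves~\eqref{eq line}.

Filter $M^*_{r+1}$ by the images of the $M^*_s$. In the spectral sequence of the
finite tower $S_{r+1}(f)\to\dots\to S_0(f)$, the $E^1$-term is the normalized
complex of $H^*Z^\bullet(f)$, cut off above degree $r+1$. For $s\leq r$ we thus
have $E^2_{s,t}=\pi_sH^tZ^\bullet(f)$, contributing to cohomological degree
$t-s$. The image of $M^n_r$ in $M^n_{r+1}$ is therefore filtered by subquotients
of $\pi_sH^{n+s}Z^\bullet(f)$ with $s\leq r$. These vanish by~\eqref{eq line}
when $n>\lambda r$.
\end{proof}

Let $k(m)$ be connective Morava $K$-theory, so that $\pi_*k(m)=\F_p[v_m]$ with
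$|v_m|=2p^m-2$.

\begin{Prop}
\label{prop lift}
Every continuous class $y\in H^dW$ lies in the image of $k(m)^dW\to H^dW$ for
all sufficiently large $m$.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem filtration}(1), $y$ comes from a class
$y_0\in H^dS_r(f_{i_0})$ for some $i_0$ and some $r\geq1$. Take any $m$ such
that $q=2p^m-2\geq\lambda r$. Let $k_j$ be the Postnikov section of $k(m)$
through degree $jq$. Then $k_0=H\F_p$, and there are fiber sequences
$$
k_{j+1}\longrightarrow k_j\longrightarrow\Sigma^{(j+1)q+1}H\F_p.
$$
Suppose we have constructed $y_j\colon S_{r+j}(f_{i_j})\to\Sigma^dk_j$. The
obstruction to lifting it to $\Sigma^dk_{j+1}$ is a cohomology class of degree
$$
d+(j+1)q+1>(j+1)\lambda r\geq\lambda(r+j).
$$
By Lemma~\ref{lem filtration}(2) this class vanishes in $M^*_{r+j+1}$, hence in
$H^*S_{r+j+1}(f_{i_{j+1}})$ for some $i_{j+1}\geq i_j$. So the restriction of
$y_j$ to this spectrum has a lift $y_{j+1}$.

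Restricting all the $y_j$ to $\Sigma^\infty_+W$ gives an element of
$\lim_jk_j^d(W)$ over $y$. By the Milnor exact sequence it comes from $k(m)^dW$.
\end{proof}

\section{Periodic homotopy groups}
\label{sec periodic}

In this section a finite complex \emph{of type $>n$} is a connected one whose
reduced integral homology is a finite $p$-group and which is $K(i)$-acyclic for
$1\leq i\leq n$. It has \emph{type $n$} if it has type $>n-1$ but not type $>n$.
For each $n\geq1$ there is a complex $V$ of type $n$ with a $v_n$ self-map
$v\colon\Sigma^dV\to V$, where $d>0$, and the cofiber of $v$ has type
$>n$~\cite{HS}. The \emph{$v_n$-periodic homotopy groups} of a space $Z$ are
$v^{-1}\pi_*\map_*(V,Z)$. For any choice of $V$ and $v$, they vanish if and only
if the Bousfield--Kuhn functor $\Phi_nZ$ does.

The functor $\Phi_n$ takes values in $T(n)$-local spectra, preserves fiber
sequences, and does not change under passage to connected covers. For a finite
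complex $A$, the spectrum $\Phi_n\map_*(A,Z)$ is the function spectrum of maps
from $A$ to $\Phi_nZ$, and it vanishes if $A$ has type $>n$. See~\cite{Ku} for
these facts. We also need the following consequence of Bousfield's
work~\cite{Bo01}, stated in \cite[Proposition~3.4]{BHM} and refined
in~\cite{BHS}.

\begin{itemize}
\item[(B)] Let $\varphi$ be a rational equivalence of connected nilpotent
$p$-local spaces with $m$-connected homotopy fiber. If $\Phi_i\varphi$ is an
equivalence for $1\leq i\leq m$, then $\varphi$ is a $K(m)$-equivalence.
\end{itemize}

\begin{Lem}
\label{lem circle}
Let $W$ be a connected loop space whose homotopy groups are killed by $p^e$.
Assume that $\Phi_iW=0$ for $1\leq i\leq m$. Then every map
$\alpha\colon S^1\to W$ induces zero on $K(m)^1$.
\end{Lem}

\begin{proof}
By (B), the map $W\to W[m]$ is a $K(m)$-equivalence. Since $K(m)^*B\Z/p^r$ is
concentrated in even degrees, it suffices to factor $S^1\to W[m]$ through
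$B\Z/p^r$ for some $r$.

There is a map $B\Z/p^e\to W[1]$ sending the generator of $\pi_1$ to $\alpha$.
Given such a map $B\Z/p^r\to W[j-1]$, the obstruction to lifting it to $W[j]$
lies in $H^{j+1}(B\Z/p^r;\pi_jW)$, with trivial coefficients. On the standard
cellular chain complexes, the projection $\Z/p^{r+e}\to\Z/p^r$ induces
multiplication by $p^{e\lfloor k/2\rfloor}$ in degree $k$. So the obstruction
vanishes on $B\Z/p^{r+e}$, and we conclude by induction on $j$.
\end{proof}

We can now prove the relative form of the main theorem.

\begin{Thm}
\label{thm relative}
Let $f\colon X\to Y$ be a map of Noetherian spaces and let $F$ be the homotopy
fiber of $f^\wedge_p$. If $\Phi_nF=0$ for all sufficiently large $n$, then
$\pi_2F$ is torsion free and $\pi_jF=0$ for $j\geq3$.
\end{Thm}

\begin{proof}
By Lemma~\ref{lem null}, $\Omega F$ is $B\Z/p$-null. Let $n\geq0$ be minimal
such that $\Phi_iF=0$ for all $i>n$. We claim that
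\begin{equation}
\label{eq vanish}
[\Sigma^2U,F]=0\quad\text{for every finite complex $U$ of type $>n$.}
\end{equation}

Put $W=\map_*(\Sigma U,F)$. This is a loop space. Its homotopy groups in
positive degrees are killed by a fixed power of $p$, because the identity of
$\Sigma^2U$ is. We have $\Phi_iW=0$ for $i\leq n$ because of the type of $U$,
and for $i>n$ because $\Phi_iF=0$. So Lemma~\ref{lem circle} applies to the base
point component of $W$, for every~$m$.

Suppose that $\pi_1W=[\Sigma^2U,F]$ is non-trivial. As a pro-$p$ group it has a
continuous surjection onto $\Z/p$, which factors through some $\pi_1W_i$. Hence
there are a continuous class $y\in H^1W$ and a map $\alpha\colon S^1\to W$ with
$\alpha^*y\neq0$. By Proposition~\ref{prop lift}, $y$ lifts to a class
$\tilde y\in k(m)^1W$ for large $m$. Then $\alpha^*\tilde y$ generates
$k(m)^1S^1=\pi_0k(m)$, so it is non-zero in $K(m)^1S^1$. This contradicts
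Lemma~\ref{lem circle} and proves~\eqref{eq vanish}.

Next we show that $n=0$. Otherwise, choose a complex $V$ of type $n$ and a $v_n$
self-map $v\colon\Sigma^dV\to V$, with cofiber $U$. By~\eqref{eq vanish} for $U$
and its suspensions, the base of the fibration
$$
\map_*(\Sigma^3V,F)\xrightarrow{\ v^*\ }\Omega^d\map_*(\Sigma^3V,F)
\longrightarrow\map_*(\Sigma^2U,F)
$$
is contractible. Hence the base point component $E$ of $\map_*(\Sigma^3V,F)$ is
an infinite loop space. It is $B\Z/p$-null since $\Omega F$ is. It is
$p$-complete since its homotopy groups are killed by a power of $p$.
McGibbon~\cite{McG} proved that the $p$-completion of the
$B\Z/p$-nullification of a connected infinite loop space with torsion
fundamental group is contractible. So $E$ is contractible and $\Phi_nF=0$,
against the choice of $n$.

Thus \eqref{eq vanish} holds for the Moore spaces $U=S^k\cup_pe^{k+1}$ with
$k\geq1$. Since $\pi_{k+3}F/p$ embeds in $[\Sigma^2U,F]$, we get $\pi_jF=0$ for
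$j\geq4$. Proposition~\ref{prop MN} finishes the proof.
\end{proof}

\begin{Thm}
\label{thm main}
Let $X$ be a connected space such that $H^*(X;\F_p)$ is a finitely generated
algebra. Then exactly one of the following holds:
\begin{itemize}
\item[(1)] the universal cover of $X^\wedge_p$ is $K(\Zp,2)^r$ for some integer
$r\geq 0$,
\item[(2)] $X^\wedge_p$ has non-trivial $v_n$-periodic homotopy groups for
infinitely many $n$.
\end{itemize}
In the second case there is an $L$ such that any $L$ consecutive homotopy groups
of $X^\wedge_p$ include a non-trivial one. Infinitely many of them contain
$p$-torsion, and every iterated loop space of $X^\wedge_p$ has infinitely many
non-trivial $k$-invariants.
\end{Thm}

\begin{proof}
The two cases exclude each other. If (2) fails, Theorem~\ref{thm relative} for
the map $X\to *$ shows that the universal cover of $X^\wedge_p$ is $K(A,2)$,
where $A$ is a torsion free abelian pro-$p$ group. To obtain (1) it remains to
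see that $A/p$ is finite.

Elements $a_1,\dots,a_r$ of $A$ which are independent mod $p$ give a map
$(\C P^\infty)^r\to K(A,2)\to X^\wedge_p$, and so a homomorphism
$H^*X\to\F_p[t_1,\dots,t_r]$. The ideal generated by the image of
$\tilde H^*X$ is closed under Steenrod operations. By Serre~\cite{Se65}, its
zero set is a union of linear subspaces defined over $\F_p$. A line defined over
$\F_p$ corresponds to a subgroup of order $p$ of the torus. The associated map
$B\Z/p\to K(A,2)$ is essential, and it remains so in $X^\wedge_p$. By (C3) it is
non-zero on $\tilde H^*X$. The zero set thus contains no such line, and is the
origin. Hence $\F_p[t_1,\dots,t_r]$ is a finitely generated $H^*X$-module, and
$r$ is at most the Krull dimension of $H^*X$.

Assume now that $\Phi_n(X^\wedge_p)\neq0$. Then some map
$\Sigma^kV\to X^\wedge_p$ remains essential after composition with all iterates
of $v\colon\Sigma^dV\to V$. For every $j\geq0$, obstruction theory gives a
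non-trivial homotopy group in a degree between $k+jd$ and $k+jd+\dim V$. This
bounds the gaps. The statement on $p$-torsion follows from Lemma~\ref{lem null}
and Proposition~\ref{prop MN}. Finally, if an iterated loop space had only
finitely many non-trivial $k$-invariants, one of its connected covers would be a
product of Eilenberg--Mac~Lane spaces. Such a product has no periodic homotopy,
since $v^j$ is zero in reduced ordinary cohomology when $jd>\dim V$.
\end{proof}

\begin{Cor}
\label{cor Whitehead}
Let $f$ be a map of simply connected finite complexes which is a $v_n$-periodic
equivalence for all sufficiently large $n$. If $\pi_2f\otimes\Q$ is surjective,
then $f$ is a $p$-local equivalence.
\end{Cor}

\begin{proof}
Completion does not change the periodic homotopy groups of these spaces. So the
homotopy fiber $F$ of $f^\wedge_p$, which is connected, has $\pi_jF=0$ for
$j\geq3$ by Theorem~\ref{thm relative}. By Miller's theorem~\cite{Mi} the source
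and target of $f^\wedge_p$ are $B\Z/p$-null, hence so are $F$ and its universal
cover $K(\pi_2F,2)$. This forces $\pi_2F/p=0$. Therefore $F$ is aspherical, and
$\pi_1F$ has no $p$-torsion. But $\pi_1F$ is the cokernel of
$\pi_2f\otimes\Zp$, a finite $p$-group. So $F$ is contractible. Thus $f$ is a
mod $p$ homology equivalence of simply connected finite complexes, and hence a
$p$-local equivalence.
\end{proof}

The Hopf map $S^3\to S^2$ shows that the condition on $\pi_2$ is needed. The
following example shows that under the hypotheses of \cite[Theorem~2.3]{CCS}
there is no bound of any kind on the gaps.

\begin{Ex}
\label{ex gaps}
Let $g$ be any function on the positive integers with $g(k)\geq2k$. Start with
$A_0=S^3$ and $d_0=3$. Given a $2$-connected finite complex $A_i$ of dimension
at most $d_i$, put $k_i=pd_i+1$ and $d_{i+1}=g(k_i)+1$. Form $A_{i+1}$ by
attaching finitely many cells, of dimensions from $k_i+1$ to $d_{i+1}$, so as to
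kill $\pi_j$ for $k_i\leq j\leq g(k_i)$. Let $X$ be the $p$-completion of the
union of the $A_i$. It is $2$-connected and $p$-complete, $H^*X$ is of finite
type, and $\pi_3X=\Zp$.

There is no cohomology in degrees $d_i<j\leq pd_i$. By instability, each of the
standard generators of the Steenrod algebra sends a class of degree at most
$d_i$ to zero or to a class of degree at most $pd_i$. So $H^{\leq d_i}X$ is a
finite submodule, and $H^*X$ is locally finite. On the other hand $\pi_jX=0$ for
$k_i\leq j\leq g(k_i)$ and all $i$. In particular $\Phi_nX=0$ for every
$n\geq1$.
\end{Ex}

\section{Homotopy groups of $p$-completed classifying spaces}
\label{sec groups}

We say that a connected space $X$ is \emph{finite over a finite group $Q$} if
there is a map $X\to(BQ)^\wedge_p$ which makes $H^*X$ a finitely generated
$H^*BQ$-module. Such a space is Noetherian by the Evens--Venkov theorem. All the
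classifying spaces we consider have this property.

\begin{Ex}
\label{ex virtual}
Let $G$ be a group with $H^*BG$ of finite type, and let $N$ be a normal subgroup
of finite index with $H^jBN=0$ for large $j$. Then $BG$ is finite over $Q=G/N$,
by Venkov's argument. Embed $Q$ in $U(n)$ and let $M$ be the homotopy fiber of
$BG\to BU(n)$. The fibration $BN\to M\to U(n)/Q$ shows that $H^*M$ is bounded,
and the principal fibration $U(n)\to M\to BG$ shows that it is of finite type.
So $H^*M$ is finite. By the Serre spectral sequence, $H^*BG$ is finitely
generated over $H^*BU(n)$, and thus over $H^*BQ$.

The finite type condition is automatic if $H^*BN$ is finite. In particular the
example covers every group having a subgroup of finite index with a finite
classifying space. Among these are finitely generated virtually nilpotent
groups, arithmetic groups, and mapping class groups of compact surfaces.
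\end{Ex}

\begin{Ex}
\label{ex plocal}
Let $X=|\mathcal L|^\wedge_p$ be the classifying space of a $p$-local finite
group $(S,\mathcal F,\mathcal L)$. This includes $(BG)^\wedge_p$ for a finite
group $G$. The space $X$ is $p$-complete, and the map $BS\to X$ is surjective on
$\pi_1$ and injective on $H^*$ \cite[Proposition~1.12, Theorem~5.8]{BLO}. The
homotopy groups of $X$ are finite $p$-groups~\cite{Ra}. Castellana and
Libman~\cite{CL} constructed a map $X\to(B\Sigma_n)^\wedge_p$ whose restriction
to $BS$ is induced by a positive multiple of the regular permutation
representation. As $H^*BS$ is finitely generated over $H^*B\Sigma_n$, so is its
submodule $H^*X$. Hence $X$ is finite over $\Sigma_n$.
\end{Ex}

For these spaces, height one can be detected with the Adams operation $\psi^p$
on $p$-adic $K$-theory. Recall that $K^0(BP;\Zp)=R(P)\otimes\Zp$ and
$K^1(BP;\Zp)=0$ for a finite $p$-group~$P$~\cite{At}.

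\begin{Lem}
\label{lem Adams}
Let $Z$ be a simply connected $p$-local space with $\Phi_1Z=0$. Then $\psi^p$ is
injective on $K^0(Z;\Zp)$.
\end{Lem}

\begin{proof}
Let $Z'$ be the homotopy fiber of the rationalization of $Z$. It is a connected
simple space with $p$-torsion homotopy groups, and $D=\pi_1Z'$ is divisible. The
map $Z'\to Z$ is a mod $p$ homology equivalence and $\Phi_1Z'=0$. By (B), the
map $Z'\to BD$ is a $K(1)$-equivalence. So we may replace $Z$ by $BD$.

The group $K^0(BD;\Zp)$ is the limit of the groups $R(A)\otimes\Zp$ over the
finite subgroups $A$ of $D$; the higher limits vanish by compactness. Given $A$,
choose a finite subgroup $A'$ with $pA'=A$. For any class $\xi$, the restriction
of $\psi^p\xi$ to $A'$ is the pull-back of $\xi|_A$ along the surjection
$p\colon A'\to A$. This pull-back is injective. So $\psi^p\xi=0$ implies
$\xi|_A=0$ for all $A$.
\end{proof}

\begin{Prop}
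\label{prop heightone}
Let $X$ be finite over a finite group $Q$, and let $Z$ be the universal cover of
$X^\wedge_p$. If there is an essential map $B\Z/p\to Z$, then
$\Phi_1(X^\wedge_p)\neq0$.
\end{Prop}

\begin{proof}
The composite $B\Z/p\to X^\wedge_p$ is essential. By (C3), the image of $H^*X$
in $H^*B\Z/p$ is a non-trivial unstable subalgebra, so it is infinite. It is
finitely generated over the image of $H^*BQ$, which is therefore infinite too.
Every map $B\Z/p\to(BQ)^\wedge_p$ is induced by a homomorphism~\cite{La}. So the
composite
$$
B\Z/p\longrightarrow Z\longrightarrow X^\wedge_p\longrightarrow(BQ)^\wedge_p
$$
is induced by a monomorphism $\Z/p\to Q$.

Let $\xi\in K^0((BQ)^\wedge_p;\Zp)=K^0(BQ;\Zp)$ be the class of the regular
representation minus its dimension. Its restriction to $\Z/p$ is non-zero, hence
so is its pull-back to $Z$. Let $p^e$ be the order of a Sylow $p$-subgroup of
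$Q$. Then $(\psi^p)^e\xi$ restricts to zero on this subgroup, so it vanishes by
transfer. Thus $\psi^p$ is not injective on $K^0(Z;\Zp)$, and $\Phi_1Z\neq0$ by
Lemma~\ref{lem Adams}.
\end{proof}

\begin{Thm}
\label{thm groups}
Let $X$ be the classifying space of
\begin{itemize}
\item[(1)] a finite group,
\item[(2)] a $p$-local finite group,
\item[(3)] a finitely generated virtually nilpotent group, or
\item[(4)] a group with mod $p$ cohomology of finite type which has a normal
subgroup $N$ of finite index such that $H^j(N;\F_p)=0$ for large $j$.
\end{itemize}
Then either $X^\wedge_p$ is aspherical, or it has non-trivial $v_n$-periodic
homotopy groups for infinitely many $n$. In the latter case, for the families
{\rm(1)} and {\rm(2)}, one of these heights is $n=1$, and any $2p-1$ consecutive
homotopy groups ($9$ if $p=2$) of sufficiently large degree include one with
$p$-torsion.
\end{Thm}

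\begin{proof}
By Examples~\ref{ex virtual} and~\ref{ex plocal}, $X$ is finite over a finite
group, so Theorem~\ref{thm main} applies. For $r>0$ the space $K(\Zp,2)^r$
receives an essential map from $B\Z/p$ and has no $v_1$-periodic homotopy. By
Proposition~\ref{prop heightone} it cannot be the universal cover of
$X^\wedge_p$. This proves the dichotomy.

For the last statement we may take $X=|\mathcal L|^\wedge_p$ as in
Example~\ref{ex plocal}. Suppose that the surjection $S\to\pi_1X$ is an
isomorphism. Then $BS\to X$ has a left homotopy inverse, so it is surjective on
$H^*$ as well as injective. Hence $X\simeq BS$ is aspherical. Otherwise the
kernel contains a subgroup of order $p$. The resulting map $B\Z/p\to X$ lifts to
the universal cover. It is essential, since its composite to
$(B\Sigma_n)^\wedge_p$ is. Proposition~\ref{prop heightone} gives
$\Phi_1X\neq0$.

A mod $p$ Moore space of large dimension has a $v_1$ self-map of degree $q$,
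where $q=2p-2$ for odd $p$ and $q=8$ for $p=2$~\cite{Ad}. So there is an
essential map $S^{k-1}\cup_pe^k\to X$ for all large $k$ in some residue class
mod $q$. For each such $k$, one of the finite $p$-groups $\pi_{k-1}X$ and
$\pi_kX$ is non-trivial. Any $q+1$ consecutive integers contain a pair $k-1,k$
with $k$ in that residue class.
\end{proof}

The further conclusions of Theorem~\ref{thm main}, on gaps, torsion, and
$k$-invariants, therefore hold in all four families whenever $X^\wedge_p$ is not
aspherical.

Two natural strengthenings of Theorem~\ref{thm main} are not proved here. We do
not know whether every sufficiently large height occurs in case (2): the proof
of~\eqref{eq vanish} needs the vanishing of $\Phi_i$ on a long interval of
heights. Also, our bound on the gaps concerns the non-trivial homotopy groups.
It bounds the gaps between groups with $p$-torsion when almost all homotopy
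groups are torsion, but we do not know whether those gaps are bounded in
general.

\begin{thebibliography}{99}

\bibitem{Ad} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5}
(1966).

\bibitem{At} M.~F. Atiyah, \emph{Characters and cohomology of finite groups},
Publ. Math. IH\'ES \textbf{9} (1961).

\bibitem{Ba} J.~Backelin, \emph{On the rates of growth of the homologies of
Veronese subrings}, in Lecture Notes in Math. 1183, Springer, 1986.

\bibitem{BHS} S.~Barkan, G.~Heuts, and Y.~Shi, \emph{On periodic homotopy and
homology equivalences of spaces}, arXiv:2604.10867.

\bibitem{BHM} T.~Barthel, G.~Heuts, and L.~Meier, \emph{A Whitehead theorem for
periodic homotopy groups}, Israel J. Math. \textbf{241} (2021);
arXiv:1811.04030.

\bibitem{BD} G.~Bastardas and A.~Descheemaker, \emph{On the homotopy type of
$p$-completions of infra-nilmanifolds}, Math. Z. \textbf{241} (2002).

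\bibitem{BF} J.~Benabent Guerrero and R.~Flores, \emph{Bousfield--Kan completion
and very large groups}, arXiv:2511.02582.

\bibitem{Bo92} A.~K. Bousfield, \emph{On the $p$-adic completions of
nonnilpotent spaces}, Trans. Amer. Math. Soc. \textbf{331} (1992).

\bibitem{Bo01} A.~K. Bousfield, \emph{On the telescopic homotopy theory of
spaces}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem{BK} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions
and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BLO} C.~Broto, R.~Levi, and B.~Oliver, \emph{The homotopy theory of
fusion systems}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{CCS} N.~Castellana, J.~A. Crespo, and J.~Scherer, \emph{On the homotopy
groups of $p$-completed classifying spaces}, arXiv:math/0507139.

\bibitem{CL} N.~Castellana and A.~Libman, \emph{Wreath products and
representations of $p$-local finite groups}, Adv. Math. \textbf{221} (2009).

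\bibitem{Dw} W.~G. Dwyer, \emph{Strong convergence of the Eilenberg--Moore
spectral sequence}, Topology \textbf{13} (1974).

\bibitem{DW} W.~G. Dwyer and C.~W. Wilkerson, \emph{Spaces of null homotopic
maps}, Ast\'erisque \textbf{191} (1990).

\bibitem{Ha} S.~Halperin, \emph{Torsion gaps in the homotopy of finite
complexes. II}, Topology \textbf{30} (1991).

\bibitem{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy
theory. II}, Ann. of Math. \textbf{148} (1998).

\bibitem{Kl} S.~Klaus, \emph{A generalization of the non-triviality theorem of
Serre}, Proc. Amer. Math. Soc. \textbf{130} (2002).

\bibitem{Ku} N.~J. Kuhn, \emph{A guide to telescopic functors}, Homology
Homotopy Appl. \textbf{10} (2008); arXiv:0802.0510.

\bibitem{La} J.~Lannes, \emph{Sur les espaces fonctionnels dont la source est le
classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES
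\textbf{75} (1992).

\bibitem{LS} J.~Lannes and L.~Schwartz, \emph{\`A propos de conjectures de Serre
et Sullivan}, Invent. Math. \textbf{83} (1986).

\bibitem{Levi} R.~Levi, \emph{On finite groups and homotopy theory}, Mem. Amer.
Math. Soc. \textbf{118} (1995).

\bibitem{Lu} J.~Lurie, \emph{Derived algebraic geometry XIII: Rational and
$p$-adic homotopy theory}, preprint, 2011.

\bibitem{Ma} M.~A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy
theory}, Topology \textbf{40} (2001).

\bibitem{McG} C.~A. McGibbon, \emph{Infinite loop spaces and Neisendorfer
localization}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem{MN} C.~A. McGibbon and J.~A. Neisendorfer, \emph{On the homotopy groups
of a finite-dimensional space}, Comment. Math. Helv. \textbf{59} (1984).

\bibitem{Mi} H.~Miller, \emph{The Sullivan conjecture on maps from classifying
spaces}, Ann. of Math. \textbf{120} (1984).

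\bibitem{Mo} F.~Morel, \emph{Ensembles simpliciaux profinis et interpr\'etation
g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math. France \textbf{124} (1996).

\bibitem{Ra} K.~Ragnarsson, \emph{Retractive transfers and $p$-local finite
groups}, arXiv:math/0510374.

\bibitem{Sc} L.~Schwartz, \emph{Unstable modules over the Steenrod algebra and
Sullivan's fixed point set conjecture}, University of Chicago Press, 1994.

\bibitem{Se53} J.-P. Serre, \emph{Cohomologie modulo $2$ des complexes
d'Eilenberg--MacLane}, Comment. Math. Helv. \textbf{27} (1953).

\bibitem{Se65} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes
profinis}, Topology \textbf{3} (1965).

\end{thebibliography}

\end{document}
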